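# Propagation of singularities for fractional-order Dirichlet problems

Claude

*Autonomous unpublished manuscript*

*2020 Mathematics Subject Classification.* Primary: 35A21, 35S15; Secondary: 35R11, 35P20, 58J47.

*Key words and phrases.* Fractional Laplacian; pseudodifferential Dirichlet problem; wave front set; billiard trajectory; limited regularity; Poisson relation.

**ABSTRACT.** Let $P$ be the fractional Laplacian $(-\Delta)^a$, or any selfadjoint elliptic pseudodifferential operator of order $2a>0$ with positive principal symbol and strongly convex cospheres. Let $P_D$ be its Dirichlet realization on a smooth bounded set. We prove the counterpart of the Melrose–Sjöstrand theorem for the waves $\exp(-it|P_D|^{1/(2a)})u_0$. Singularities follow billiard trajectories, including gliding and diffractive ones, with one exception: at normal incidence they can jump to any other boundary point. For $u_0\in L_2$, jumps are invisible below the Sobolev order $1+2a$. This threshold is sharp for $(-\Delta)^a$, $0<a<1$, where one incoming ray can produce outgoing rays from the whole boundary, and where data in $C_0^\infty$ develop interior singularities. A Poisson relation for the eigenvalues follows. The propagation theorem requires no transmission condition.

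## 1. Introduction

### 1.1 The wave problem

This paper describes how singularities travel in nonlocal Dirichlet problems. Let $\Omega\subset\mathbb R^n$, $n\ge2$, be bounded, open and smooth. Let $P$ be the fractional Laplacian, or a pseudodifferential operator ($\psi$do) of order $2a$ as specified below. Its Dirichlet realization $P_D$ is the selfadjoint operator in $L_2(\Omega)$ defined by the form $(Pv,v)$ on
$$\dot H^a(\overline\Omega)=\{v\in H^a(\mathbb R^n)\mid \operatorname{supp}v\subset\overline\Omega\}.$$
We study the function
$$u(t)=e^{-it\Lambda}u_0,\qquad \Lambda=|P_D|^{1/(2a)},\qquad u_0\in L_2(\Omega),\tag{1.1}$$
extended by zero to $\mathbb R^{1+n}$. Apart from finitely many eigenmodes, it solves
$$r^+Pu=|D_t|^{2a}u\ \text{ on }\mathbb R\times\Omega,\qquad u=0\ \text{ for }x\notin\overline\Omega,\tag{1.2}$$
where $r^+$ is restriction to $\Omega$. For $P=-\Delta$ this is the wave equation. For $P=(-\Delta)^{1/2}+V$, (1.1) describes the Schrödinger evolution $i\partial_tu=r^+Pu$.

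The stationary problem $r^+Pv=g$ has a regularity theory of all orders, developed by Ros-Oton and Serra [13] and Grubb [4]. Grubb then showed in [6] that this theory does not carry over to the heat and resolvent equations: regularity at $\partial\Omega$ beyond a fixed level forces additional boundary values to vanish. For the heat equation the defect stays at the boundary. Under (1.1) it can move.

For $P=-\Delta$, the motion of singularities is governed by the theorem of Melrose and Sjöstrand [12]. We show that its literal analogue is false for the fractional Laplacian, and we prove the law that replaces it.

### 1.2 On the operators and the rays

**Hypothesis 1.1.** For some $a>0$, $P$ is a formally selfadjoint $\psi$do with symbol in $S^{2a}_{1,0}$, possibly with a smoothing operator added. For $|\xi|\ge1$ its symbol differs from $p_0=F(x,\xi)^{2a}$ by a symbol of order $<2a$. Here $F$ is smooth, positive and homogeneous of degree 1 for $\xi\neq0$, and $\partial_\xi^2(F^2)$ is positive definite.

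Examples are $(-\Delta)^a+V$ with real $V\in C^\infty$, and powers of positive second-order elliptic operators. The symbol need not be even.

Let $d$ be a smooth defining function for $\Omega$, positive inside and equal to the signed distance near $\partial\Omega$. Set $\nu=\nabla d$.

**Definition 1.2.** A *billiard trajectory* is a curve $(x(t),\xi(t))$ with $x(t)\in\overline\Omega$, $F(x,\xi)$ a positive constant, $x$ continuous and $\xi$ of locally bounded variation, such that
$$dx=\partial_\xi F\,dt,\qquad d\xi=-\partial_xF\,dt+\nu(x)\,d\mu .\tag{1.3}$$
Here $\mu\ge0$ is a measure carried by the times where $x(t)\in\partial\Omega$.

A point $(x,\xi)$ is *normal* if $x\in\partial\Omega$ and $\xi$ is a nonzero multiple of $\nu(x)$. A *ray* follows billiard trajectories, except that on arrival at a normal point it may restart from any outgoing normal point with the same value of $F$. This is called a *jump*. Both one-sided limits at each time are counted as points of the curve.

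For Riemannian $F$, billiard trajectories are generalized bicharacteristics in the sense of Melrose and Sjöstrand; see Remark 4.5. In particular, they cannot creep along a strictly convex obstacle.

### 1.3 Preview of results

A point lies outside $\operatorname{WF}^s(u)$ if $\|b(t,x,hD_t,hD_x)u\|_{L_2}=O(h^s)$ as $h\to0$, for some $b\in C_0^\infty$ not vanishing there. This is microlocal $B^s_{2,\infty}$-regularity. We let $\operatorname{WF}^\infty$ denote the usual wave front set, and put
$$S^s(u)=\{(t,x,\xi)\mid x\in\overline\Omega,\ F(x,\xi)=1,\ (t,x,-1,\xi)\in \operatorname{WF}^s(u)\}.$$

**Theorem 1.3.** *Let $P$ satisfy Hypothesis 1.1, let $u$ be given by (1.1), and let $0<s\le\infty$.*

$1^\circ$ *Every non-normal point of $S^s(u)$ lies on a ray that is defined for all $t$ and contained in $S^s(u)$. If $S^s(u)$ contains a normal point at time $t_0$, then it contains such a ray passing through a normal point at time $t_0$. If $S^\infty(u)$ is empty, then $u_0\in\bigcap_kD(P_D^k)$.*

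$2^\circ$ *If $s<1+2a$, then $S^s(u)$ is a union of billiard trajectories defined for all $t$.*

This is proved in Sections 3–5. Section 6 shows that jumps do occur, and that $2^\circ$ fails for every $s>1+2a$.

**Theorem 1.4.** *Let $P=(-\Delta)^a$, $0<a<1$. For sufficiently small $t_1>0$, set*
$$\Gamma=\{(t,\,x+t\nu(x),\,\nu(x))\mid x\in\partial\Omega,\ 0<t<t_1\}.$$

$1^\circ$ *For each $x_0\in\partial\Omega$ there is a $u_0\in L_2(\Omega)$ with the following properties. For $-t_1<t<0$, the set $S^\infty(u)$ consists of the single ray $(t,x_0-t\nu(x_0),-\nu(x_0))$. Nevertheless $\Gamma\subset S^s(u)$ for every $s>1+2a$.*

$2^\circ$ *If $u_0\in C_0^\infty(\Omega)$ is nonnegative and not zero, then $\Gamma\subset S^s(u)$ for every $s>\frac12+2a$.*

Section 7 gives a spectral consequence.

**Theorem 1.5.** *Let $P$ satisfy Hypothesis 1.1, and let $\lambda_j$ be the eigenvalues of $\Lambda$. The distribution $\sum_je^{-iT\lambda_j}$ is smooth near every $T\ne0$ for which $|T|$ is neither a period of a periodic billiard trajectory, nor a finite sum of durations of billiard trajectories that begin and end at normal points.*

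We do not decide the endpoint $s=1+2a$ in Theorem 1.3, nor whether all the lengths allowed in Theorem 1.5 are singular.

### 1.4 Earlier work

The closest earlier work is that of Ivrii [9]. On the way to a two-term Weyl law for powers of the Laplacian, he gives bounds for the speed of propagation along the boundary, and states a reflection theorem with error $O(h^\infty)$ along transversal trajectories. By Theorem 1.4, such a statement for (1.1) has to exclude normal incidence. The excluded trajectories have measure zero.

In one dimension, Zhang [18] recently found an alternating term in the eigenvalue asymptotics on an interval. As a correction to the frequency it has order $-1-2a$, in agreement with our threshold. Interior eigenfunction estimates were obtained by Huang, Sire and Zhang [8]. We know of no earlier theorem for these operators that covers gliding and diffractive rays. For the Laplacian, the Poisson relation on domains goes back to Andersson and Melrose [1].

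We use the positive commutator method of [7, 12], in a variational form as in Vasy [17]. The role of a boundary term with a sign is familiar from the semiclassical measures of Gérard and Leichtnam [3]. In our case the sign comes from a one-sided version of the Pohozaev identities of [14, 5]. We obtain it by inward translations, a device used for regularity by Savaré [15] and by Borthagaray and Nochetto [2]. Equations like (1.3) are standard in the theory of impacts; see Schatzman [16]. Section 6 relies on Kwaśnicki's half-line eigenfunctions [10, 11].

## 2. Preliminaries

### 2.1 Spaces and operators

We use the semiclassical calculus [19] on $\mathbb R^{1+n}$, with covariables $(\tau,\xi)$. *Negligible* means $O(h^\infty)$. The letter $\gamma$ denotes positive exponents that may decrease from line to line. They are independent of the cutoffs, and of the order reached in an induction.

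Fix a smooth radial cutoff $\chi$, equal to 1 on the unit ball and supported in the ball of radius 2. Fix also $\eta\in C^\infty(\mathbb R)$ with $\eta(r)=0$ for $r\le1$ and $\eta(r)=1$ for $r\ge2$.

Let $\mathcal H^r$ have the norm $\|w\|_r=\|\langle hD_x\rangle^rw\|_{L_2(\mathbb R^{1+n})}$, and let $\dot{\mathcal H}^a$ consist of the elements of $\mathcal H^a$ supported in $\mathbb R\times\overline\Omega$. By $L_2H^r$ we mean the $h$-independent space $L_2(\mathbb R;H^r(\mathbb R^n))$. We also need the norms
$$\|w\|_{r,*}=\|m(hD_x)w\|_r,\qquad m(\xi)=\langle\xi\rangle^{1/2}\langle h^2\xi\rangle^{-1/2}.$$
Here $1\le m\le h^{-1}$, and
$$|e^{-iz\cdot\xi}-1|\le C|z|\,m(\xi)^2\quad\text{for }|z|\ge h^2.\tag{2.1}$$
By interpolation, operator bounds that hold on the whole scale $\mathcal H^r$ also hold for the starred norms, uniformly in $h$.

Changing $P$ away from $\overline\Omega$, we may assume that its symbol estimates and its ellipticity are uniform on $\mathbb R^n$. Let $J=\,]-4,-\frac14[$. Let $\theta>0$ be smooth, constant for large $|\tau|$, and equal to $|\tau|^{2a}$ on $J$. Set
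$$L=h^{2a}P-\theta(hD_t),\qquad \ell=p_0-\theta(\tau),\qquad \Sigma=\{\ell=0,\ x\in\overline\Omega,\ \tau\in J\},$$
and $\partial\Sigma=\Sigma\cap\{d=0\}$. All microlocalization takes place in $\tau\in J$. On $\Sigma$ the Hamilton field $H_\ell$ is a positive multiple of $H=\partial_t+H_F$.

Since $p_0$ is not smooth at $\xi=0$, we split
$$L=L^\sharp+h^{2a}P^\flat,\qquad P^\flat=P\chi(hD_x/\varepsilon_0).$$
Then $L^\sharp$ is a semiclassical $\psi$do, with symbol $\ell+O(h^\gamma\langle\xi\rangle^{2a})$ for $|\xi|\ge2\varepsilon_0$. We always take $\varepsilon_0$ small relative to the other cutoffs present. Thus the product of $P^\flat$ with an operator that vanishes microlocally near $\xi=0$ is negligible.

For $\zeta\in C_0^\infty(\mathbb R^n)$ the commutator $[P,\zeta]$ has order $2a-1$. Hence
$$\|[L,\zeta]w\|_{r-2a}\le Ch^{\kappa_0}\|w\|_r,\qquad\kappa_0=\min\{1,2a\}.\tag{2.2}$$

Finally, $\Pi=\operatorname{Op}(\varpi(\ell))$, where $\varpi\in C_0^\infty(\mathbb R)$ is real, equals 1 near 0, and has small support.

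### 2.2 Cells and localizers

Near $\partial\Omega$ we use coordinates $x'\in\partial\Omega$, $x_n=d$, in a two-sided collar so thin that $|\xi'|\le2|\xi|$. We write $y=(t,x,\tau,\xi')$. Functions are carried to charts as half-densities.

We divide the phase space over $\overline\Omega$ into *cells*. On each cell, $t$ and $\tau$ are constant.

* An *interior cell* is a point with $x\in\Omega$ and $\xi\ne0$.
* A *boundary cell* is a line $\{y=y_0,\ \xi_n\in\mathbb R\}$ with $x_n=0$ and $\xi'\neq0$.
* The *normal cell* at $(t_0,\tau_0)$ consists of all normal points together with all points $(x,0)$, $x\in\overline\Omega$.

By convexity, a boundary cell meets $\Sigma$ in at most two points. If there are two, the cell is *transversal*. The points $z_\pm$ then satisfy $\pm Hd(z_\pm)>0$ and $\xi_n(z_+)>\xi_n(z_-)$. If there is one, it is *glancing*, and there $\partial_{\xi_n}\ell=0<\partial^2_{\xi_n}\ell$. At normal points $Hd\ne0$, by Euler's identity.

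Each cell $c$ has standard neighborhoods $N_\varepsilon(c)$. For an interior cell this is the ball of radius $\varepsilon$. For a boundary cell it is the set where each component of $y-y_0$ is smaller than $\varepsilon$ in absolute value. For a normal cell it is
$$\{|t-t_0|<\varepsilon,\ |\tau-\tau_0|<\varepsilon\}\cap\big(\{|d|<\varepsilon,\ |\xi'|<\varepsilon\}\cup\{x\in\Omega,\ |\xi|<\varepsilon/2\}\big).$$

A *localizer* is a sum of products of semiclassical operators of the following three kinds, each compactly microlocalized in its own variables:

* operators $\beta(t,hD_t)$;
* tangential operators $b(t,x,hD_t,hD_{x'})$ in a boundary chart;
* $\psi$do's on $\mathbb R^{1+n}$ with kernel compactly supported in $(\mathbb R\times\Omega)^2$.

Kernels are cut off so as to have compact support in time and in the charts. In local coordinates a localizer has a symbol with bounded derivatives of all orders, so the usual calculus applies. A localizer $B$ and its adjoint both preserve $\dot{\mathcal H}^a$. Therefore $r^+Bg$ depends only on $r^+g$. We write $B\prec B'$ if $B'=I$ microlocally on a uniform neighborhood of the microsupport of $B$.

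A localizer is *admissible* if it coincides microlocally with some $\beta(t,hD_t)$ near $\{x\in\overline\Omega,\ \xi=0\}$. Its symbol $b$ is then constant on cells. Since $\beta(t,hD_t)$ commutes with $P^\flat$, we have for $w$ supported in $\mathbb R\times\overline\Omega$
$$[L,B]w=[L^\sharp,B]w+O(h^\infty)\quad\text{near }\mathbb R\times\overline\Omega.\tag{2.3}$$
The operator $\frac ih[L^\sharp,B]$ is bounded from $\mathcal H^r$ to $\mathcal H^{r-2a}$. Its microsupport is contained in that of $B$, and its principal symbol near $\overline\Omega$ is $H_\ell b$.

For small $\varepsilon<\varepsilon'$ there is an admissible localizer, with symbol in $[0,1]$, that equals $I$ on $N_\varepsilon(c)$ and has microsupport in $N_{\varepsilon'}(c)$. For a normal cell one takes $\beta(t,hD_t)(I-(I-C_1)(I-C_2))$. Here $C_1$ is a tangential cutoff to small $|d|$ and $|\xi'|$, and $C_2$ is an interior cutoff to small $|\xi|$.

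### 2.3 Families of solutions

We consider families $u=u_h$ supported in $\mathbb R\times\overline\Omega$ such that, for some $N$,
$$r^+Lu=r^+g,\qquad \|\langle t\rangle^{-1}u\|_a+\|\langle t\rangle^{-1}g\|_0=O(h^{-N}).\tag{2.4}$$
The main example is $u=e^{-it\Lambda}\psi(h\Lambda)v$ with $\psi\in C_0^\infty(-J)$, $\|v\|\le1$ and $g=0$.

A cell $c$ is *free* if $Bg$ is negligible for all localizers $B$ with microsupport in some $N_\varepsilon(c)$. For finite $s$, let $W^s$ be the union of the sets $c\cap\Sigma$ that contain a point where $u$ is not microlocally $O(h^s)$. This set is closed in $\Sigma$.

We shall need forward and backward solution operators. Given $\psi\in C_0^\infty(-J)$, put $\tilde\psi(\lambda)=2a\lambda^{2a-1}\psi(\lambda)$, and choose $\psi_1\in C_0^\infty(-J)$ equal to 1 near $\operatorname{supp}\psi$. With $\lambda=\max\{E,0\}^{1/(2a)}$,
$$\frac{\tilde\psi(-\tau)}{E-\theta(\tau)}=\frac{\psi_1(\lambda)\psi(-\tau)}{\lambda+\tau}+\varrho(E,\tau),$$
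where $\varrho$ is smooth and all its $\tau$-derivatives are $O(\langle E\rangle^{-1})$. Define
$$G_\pm g=\frac ih\int_{\mp\infty}^te^{-i(t-t')\Lambda}\psi_1(h\Lambda)\big(\psi(-hD_t)g\big)(t')\,dt'+\varrho(h^{2a}P_D,hD_t)g.\tag{2.5}$$
Then $r^+LG_\pm g=\tilde\psi(-hD_t)g$. Moreover, $G_+g$ is negligible before the time support of $g$, and $G_-g$ is negligible after it. The functions of $P_D$ in (2.5) map the dual of $\dot H^a(\overline\Omega)$ into $\dot H^a(\overline\Omega)$, uniformly in the semiclassical norms. In Sections 5 and 6 we choose $\psi$ so that $\tilde\psi=1$ on the frequencies under consideration.

## 3. Commutator estimates at the boundary

### 3.1 The equation on the whole space

The equation $r^+Lw=r^+f$ says that $(Lw,\varphi)=(f,\varphi)$ for $\varphi\in\dot{\mathcal H}^a$. We first show that when $f$ is small, $Lw$ is also small outside $\Omega$. The reason is that a $\psi$do is a superposition of translations, and that in a boundary chart each translation, or else its adjoint, preserves support in $\overline\Omega$. We write $T_zw(t,x)=w(t,x-hz)$.

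**Lemma 3.1.** *Let $w\in\dot{\mathcal H}^a$, $\|w\|_a\le1$ and $r^+Lw=r^+f$. Let $B$ have a symbol $b(x,\tau,\xi)$ supported in $|\xi|\le2/\varepsilon$, with each derivative bounded by a power of $1/\varepsilon$. Then for some $K$,*
$$|(Lw,Bw)|\le C\varepsilon^{-K}\big(\|f\|_{-a}+h+h^{2a}\|w\|^2_{L_2H^{a-1/2}}\big).\tag{3.1}$$

*Proof.* By Plancherel's theorem in $t$, we may regard $\tau$ as a parameter. Decompose $B$ into terms $\zeta B$ by a partition of unity in $x$. If $\operatorname{supp}\zeta\subset\Omega$, the equation applies directly. If $\zeta$ vanishes near $\overline\Omega$, then $\zeta Bw=O(h\varepsilon^{-K})$ by the decay of the kernel.

In a boundary chart, $\zeta B$ equals
$$\int_{|z|\le h^{-1/2}}k_z(x)T_z\,dz$$
up to an error $O(h\varepsilon^{-K})$. Any fixed number of $x$-derivatives of $k_z$ are $O(\varepsilon^{-K}\langle z\rangle^{-n-2})$, for suitable $K$. We extend the translations to $\mathbb R^n$ as flows of compactly supported vector fields.

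Put $A=k_zT_z$. If $z_n\ge0$, then $Aw\in\dot{\mathcal H}^a$, so $(Lw,Aw)=(f,Aw)$. If $z_n<0$, then $A^*w\in\dot{\mathcal H}^a$, so
$$(Lw,Aw)=(A^*w,f)+(w,[L,A]w).$$
Here $[L,A]=h^{2a}[P,k_z]T_z+h^{2a}k_z[P,T_z]$. The operator $[P,k_z]$ has order $2a-1$, and $T_z^{-1}PT_z-P$ is $O(h|z|)$ as an operator of order $2a$. Integration in $z$ gives (3.1). ∎

We also use the following inequality. Suppose that $r^+Lv=r^+f$, and that $v$ and $T_zv$ lie in $\dot{\mathcal H}^a$. Expanding the left-hand side gives
$$(L(T_z-1)v,(T_z-1)v)=((T_z^*LT_z-L)v,v)-2\operatorname{Re}(f,(T_z-1)v).$$
Gårding's inequality reads $(L\varphi,\varphi)\ge c\|\varphi\|_a^2-C\|\varphi\|^2_{a-1}$, and $\|(T_z-1)v\|_{a-1}\le C|z|\,\|v\|_a$. Hence
$$c\|(T_z-1)v\|_a^2-C|z|^2\|v\|^2_a\le((T_z^*LT_z-L)v,v)-2\operatorname{Re}(f,(T_z-1)v).\tag{3.2}$$

**Lemma 3.2.** *Let $0<\kappa\le\kappa_0$. There is a $\gamma>0$ with the following property. If $w\in\dot{\mathcal H}^a$ and $r^+Lw=r^+f$, with $\|w\|_{a,*}\le1$ and $\|f\|_{-a,*}\le h^\kappa$, then*
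$$\|Lw\|_{-a}+\|(I-\Pi)w\|_{a,*}\le Ch^\gamma.\tag{3.3}$$

*Proof.* We first bound the high frequencies. Let $v=\zeta w$, where $\zeta(x)$ has small support. By (2.2), $v$ satisfies the same hypotheses as $w$, up to a constant. There is an open cone of vectors $z$ such that the Euclidean translate $T_zv$ lies in $\dot{\mathcal H}^a$ when $|z|\le1$. For such $z$ with $|z|\ge h^2$, (3.2) and (2.1) give
$$\|(T_z-1)v\|^2_a\le C(h^\kappa|z|+|z|^2).$$
Average this over the part of the cone where $\frac1{2R}\le|z|\le\frac1R$. The average of $|e^{-iz\cdot\xi}-1|^2$ is bounded below for $|\xi|\ge R$. Hence
$$\|1_{|hD_x|\ge R}\,v\|_a^2\le C(h^\kappa R^{-1}+R^{-2}),\qquad 1\le R\le\tfrac12h^{-2}.$$
Summation over dyadic frequencies and over a partition of unity yields
$$\|1_{|hD_x|\ge R}\,w\|^2_{a,*}\le C(h^\kappa|\log h|+R^{-1}).\tag{3.4}$$

Next, for $h\le\varepsilon\le1$, apply Lemma 3.1 to
$$B=\langle hD_x\rangle^{-2a}\big(L-h^{2a}P\chi(hD_x/\varepsilon)\big)\chi(\varepsilon hD_x).$$
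The removed low-frequency operator has norm $O(\varepsilon^{2a})$. Therefore
$$\|Lw\|_{-a}^2=(Lw,\langle hD_x\rangle^{-2a}Lw)\le C\big(\varepsilon^{-K}h^\kappa+\varepsilon^{2a}+\|1_{|hD_x|\ge1/\varepsilon}\,w\|_a\big).$$
Taking $\varepsilon$ to be a small power of $h$, we get $\|Lw\|_{-a}\le Ch^\gamma$.

Finally, let $X=\chi(hD_x/\varepsilon_1)$ with $\varepsilon_1$ small and fixed. Then $[L,X]=O(h)$, and $h^{2a}P$ is small compared with $\min\theta$ on the range of $X$. So $\|Xw\|_0\le C(\|Lw\|_{-a}+h)$. On the microsupport of $(I-\Pi)(I-X)$, $L$ is an elliptic semiclassical $\psi$do. It follows that $\|(I-\Pi)w\|_a\le Ch^\gamma$. Combining this with (3.4), for $R$ a small power of $1/h$, gives the bound in the starred norm. ∎

From now on, $u$ satisfies (2.4).

**Lemma 3.3.** *Let $B_0\prec B_1\prec\cdots$ be admissible localizers such that every $B_jg$ is negligible. Suppose $u$ is $O(h^s)$ at every point of $\Sigma$ in their microsupports. Then $\|B_0u\|_{a,*}=O(h^s)$.*

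*In particular, if $c$ is free and $c\cap W^s=\emptyset$, then $\|Bu\|_{a,*}=O(h^s)$ for all localizers $B$ with microsupport in a sufficiently small $N_\varepsilon(c)$.*

*Proof.* By (2.3), $r^+LB_ju=r^+[L^\sharp,B_j]B_{j+1}u+O(h^\infty)$. After normalization, Lemma 3.2 gives
$$\|B_ju\|_{a,*}\le C\|\Pi B_ju\|_0+Ch^\gamma\big(\|B_{j+1}u\|_{a,*}+h^s\big).\tag{3.5}$$
The first term is $O(h^s)$ when $\operatorname{supp}\varpi$ is small. Since $u$ is polynomially bounded, finitely many iterations prove the claim. ∎

### 3.2 An inequality for monotone symbols

Call a smooth real function $q$ *monotone* if it has these two properties:

* $q(z_+)\ge q(z_-)$ in every transversal cell;
* near the normal points, $q|_{\partial\Sigma}$ is a function of $(t,\tau)$ alone.

Call $q$ *neutral* if both $q$ and $-q$ are monotone.

**Proposition 3.4.** *There is a $\gamma>0$ with the following property. Let $q\in C_0^\infty$ be monotone, and let $\operatorname{supp}q\cap\Sigma$ lie in free cells and outside $W^\sigma$. If $\operatorname{supp}\varpi$ is sufficiently small, then*
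$$\operatorname{Re}\big(\operatorname{Op}(\varpi(\ell)^2H_\ell q)u,u\big)\le Ch^{2\sigma+\gamma}.\tag{3.6}$$

*Proof.* Cover $\operatorname{supp}q\cap\Sigma$ by finitely many small neighborhoods $N_{\varepsilon/2}(c_j)$. Let $b_j$ be symbols of admissible localizers, with values in $[0,1]$, equal to 1 on these sets and supported in $N_\varepsilon(c_j)$. The functions $\zeta_j=b_j\prod_{i<j}(1-b_i)$ are again such symbols, and their sum is 1 near $\operatorname{supp}q\cap\Sigma$. The remainder $(1-\sum\zeta_j)q$ contributes negligibly when $\operatorname{supp}\varpi$ is small.

It therefore suffices to treat one monotone term $\zeta_jq$. We call it $q$, and we call its cell $c$. If $c$ is normal, we take $\varepsilon$ so small that the original function depends only on $(t,\tau)$ on $\partial\Sigma\cap N_\varepsilon(c)$. The new $q$ then agrees on $\partial\Sigma$ with the symbol of an admissible localizer.

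Let $B$ be admissible, equal to $I$ on $N_{2\varepsilon}(c)$, with microsupport in $N_{3\varepsilon}(c)$. Put $w=h^{-\sigma}Bu$. By Lemma 3.3 and (2.3),
$$\|w\|_{a,*}\le C,\qquad r^+Lw=r^+f,\qquad\|f\|_{-a,*}\le Ch,$$
and $f$ is microlocally negligible on $N_{2\varepsilon}(c)$. Thus (3.3) holds. For real symbols $k$ supported in $N_{3\varepsilon/2}(c)$, set
$$\mathcal N(k)=\operatorname{Re}\big(\operatorname{Op}(\varpi(\ell)^2H_\ell k)w,w\big).$$
We must show that $\mathcal N(q)\le Ch^\gamma$. In each of the following four steps, the constant is polynomially bounded by a fixed number of derivatives of the symbols involved.

(i) *If $k=\ell k_1$, then $\mathcal N(k)=O(h^\gamma)$.* Indeed, the operator defining $\mathcal N(k)$ is $\operatorname{Op}(\varpi(\ell)^2H_\ell k_1)L+O(h^\gamma)$, and (3.3) applies.

(ii) *If $k=d\,k_1$, then $\mathcal N(k)=O(h^\gamma)$.* Let $A$ be the Weyl quantization of $\varpi(\ell)^2k$. Since $\frac ih[L,A]$ has principal symbol $\varpi(\ell)^2H_\ell k$,
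$$|\mathcal N(k)|\le2h^{-1}|(Lw,Aw)|+Ch^\gamma.$$
Put $\varphi=(1-\eta(d/h))Aw$. If $d(x)\le2h$ and $\tilde x\in\overline\Omega$, then $|d(x)|\le C(h+|x-\tilde x|)$. The rapid decay of the kernel of $A$ on the scale $h$ therefore gives $\|\varphi\|_a\le Ch$. Since $Aw-\varphi\in\dot{\mathcal H}^a$,
$$(Lw,Aw)=(f,Aw)+(Lw-f,\varphi)=O(h^{1+\gamma}).\tag{3.7}$$

(iii) *If $k$ is the symbol of an admissible localizer $A$, then $\mathcal N(k)=O(h^\gamma)$.* Both $Aw$ and $A^*w$ lie in $\dot{\mathcal H}^a$. Hence
$$([L,A]w,w)=(Aw,f)-(f,A^*w),$$
which is negligible. By (2.3) and (3.3), we may replace $L$ by $L^\sharp$ and $w$ by $\Pi w$ in $\frac ih([L,A]w,w)$, with error $O(h^\gamma)$. The real part of the resulting expression is $\mathcal N(k)+O(h^\gamma)$.

(iv) *If $c$ is a boundary cell and $b(y)$ is a real tangential symbol, then $\mathcal N(b^2\xi_n)\le Ch^\gamma$.* Let $A=\operatorname{Op}(b)$ and $v=Aw$. Let $T=T_z$ be the translation in the chart with $z=(0,\dots,0,h^2)$. In (3.2), drop the first term and divide by $h^3$. This gives
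$$-Ch\le\big(h^{-3}(T^*LT-L)v,v\big)-2\operatorname{Re}\big(h^{-1}[L^\sharp,A]w,\ h^{-2}(T-1)v\big).$$
By (2.1), the right-hand side is a quadratic form in $w$ that is bounded in $\|\cdot\|_{a,*}$. We may therefore replace $w$ by $\Pi w$, with error $O(h^\gamma)$.

On the microsupport of $\Pi$, the operators $h^{-3}(T^*LT-L)$, $h^{-1}[L^\sharp,A]$ and $h^{-2}(T-1)$ have principal symbols $\partial_{x_n}\ell$, $-iH_\ell b$ and $-i\xi_n$. The form thus has principal symbol
$$b^2\partial_{x_n}\ell-2b\,\xi_nH_\ell b=-H_\ell(b^2\xi_n).$$
This proves (iv).

The differentials of $d$ and $\ell$ are independent on $\partial\Sigma$, because $\partial_\tau\ell\ne0$. Hence a symbol vanishing on $\partial\Sigma$ has the form $\ell k_1+d\,k_2$ on the support of $\varpi(\ell)$. By (i) and (ii), $\mathcal N(k)$ depends only on $k|_{\partial\Sigma}$, up to $O(h^\gamma)$. This settles the case of an interior cell. Together with (iii), it also settles the case of a normal cell.

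Now let $c$ be a boundary cell. On $\partial\Sigma$ we can write $q=q_0+q_1\xi_n$ with tangential symbols $q_0,q_1$. This follows by interpolation at the two roots if $c$ is transversal, and by Malgrange's division theorem if $c$ is glancing. Let $Y$ be the projection of $\partial\Sigma$ to the $y$-variables. Monotonicity gives $q_1\ge0$ at transversal cells. These are dense in $Y$, as one sees by varying $\tau$. So $q_1\ge0$ on $Y$.

For $0<\alpha<1$, take a cutoff $\chi_\alpha$ with values in $[0,1]$, equal to 1 on $Y$ and supported within distance $\alpha$ of $Y$. Its derivatives of order $j$ can be taken $O(\alpha^{-j})$. Then $\chi_\alpha q_1+C_0\alpha\ge\alpha$ for a constant $C_0$. Choose a tangential cutoff $b_0$ equal to 1 on $\operatorname{supp}q_1$, and put $b_1=b_0(\chi_\alpha q_1+C_0\alpha)^{1/2}$. On $\partial\Sigma$,
$$q=q_0+b_1^2\xi_n-C_0\alpha\,b_0^2\xi_n .$$
Steps (i)–(iv) now give $\mathcal N(q)\le C\alpha^{-K}h^\gamma+C\alpha$. Taking $\alpha$ to be a small power of $h$ ends the proof. ∎

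## 4. The propagation along rays

In this section $s$ is finite, until the proof of Theorem 1.3.

**Lemma 4.1.** *Let $O$ be an open set such that $O\cap\Sigma$ is a union of sets $c\cap\Sigma$ with $c$ free. Let $\phi,\zeta\in C^\infty(O)$ be real, with $\zeta$ neutral. Put*
$$K=\Sigma\cap\operatorname{supp}\zeta\cap\{\phi\ge0\},\qquad K_+=\Sigma\cap\{\zeta\ne0,\ \phi>0\}.$$
*Assume the following.*

(a) *$K$ is compact, and $K\cap\operatorname{supp}\nabla\zeta$ is disjoint from $W^s$.*

(b) *For one choice of sign, $\pm\phi$ is monotone and $\pm H\phi>0$ on $K$.*

(c) *For every $\sigma$: if $u$ is $O(h^\sigma)$ at all points of $K_+$, then $K_+\cap W^\sigma=\emptyset$.*

*Then $K_+\cap W^s=\emptyset$. Condition (c) is automatic when $\phi$ is neutral.*

*Proof.* Suppose that $K_+\cap W^\sigma=\emptyset$ for some $\sigma<s$. This is true for $\sigma=-N$. Let $\chi_0(r)=e^{-1/r}$ for $r>0$, and $\chi_0(r)=0$ otherwise. For $\alpha>0$ put $q=\pm\chi_0(\phi-\alpha)\zeta^2$, cut off outside a small neighborhood of $K$.

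Proposition 3.4 applies to $q$. Near $K$ we have $H_\ell q=k^2+k'$, where
$$k=\zeta\,\big(\pm H_\ell\phi\cdot\chi_0'(\phi-\alpha)\big)^{1/2}$$
is smooth and $k'$ is supported in $\operatorname{supp}\nabla\zeta\cap\{\phi\ge0\}$. Hence
$$\|\operatorname{Op}(\varpi(\ell)k)u\|_0^2\le Ch^{2\sigma+\gamma}+Ch^{2s}.$$
Since $\alpha$ is arbitrary, $u$ is $O(h^{\sigma'})$ on $K_+$, where $\sigma'=\min\{s,\sigma+\gamma/2\}$. By (c), $K_+\cap W^{\sigma'}=\emptyset$. Finitely many such steps reach $s$.

If $\phi$ is neutral, then $K_+$ is a union of sets $c\cap\Sigma$, which gives (c). ∎

**Lemma 4.2.** $1^\circ$ *An integral curve of $H$ in $\Sigma$ that runs through free interior cells is either contained in $W^s$ or disjoint from it.*

$2^\circ$ *Let $c$ be a free transversal or normal cell with $c\cap\Sigma\subset W^s$. Then $W^s$ contains a short outgoing integral curve of $H$ starting in $c$, and a short incoming one ending in $c$.*

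*Proof.* Near a point $z_0$ of the curve in $1^\circ$, put $r=t-t(z_0)$. Let $\omega$ be constant along $H$, and equal to the squared distance from $z_0$ on $\{r=0\}$. Suppose the curve is outside $W^s$ at $r=\delta$, where $\delta>0$ is small. Take
$$\phi=\alpha(\delta+r)-\omega,\qquad\zeta=\zeta(r),\tag{4.1}$$
where $\zeta$ falls from 1 to 0 in a short interval around $\delta$. For small $\alpha>0$, Lemma 4.1 shows that $z_0\notin W^s$. Replacing $r$ by $-r$ gives the other direction. This proves $1^\circ$.

For $2^\circ$, note that $H$ is transversal to $\{d=0\}$ at the points of $c\cap\Sigma$. Near these points let $r$ be the flow time from $\{d=0\}$. On $\Sigma$, it is positive only on outgoing curves. Let $\omega$ be constant along $H$, with the following values on $\{d=0\}$:

* $|y-y_0|^2$ if $c$ is transversal;
* $(t-t_0)^2+(\tau-\tau_0)^2+\omega_0(|\xi'|)$ if $c$ is normal, where $\omega_0$ vanishes on a short interval $[0,\varepsilon]$ and is positive beyond it.

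The functions in (4.1) are then neutral. Suppose that no outgoing curve lies in $W^s$. By $1^\circ$, their points at $r=\delta$ form a compact set disjoint from $W^s$. For small $\alpha$ and $\varepsilon$, Lemma 4.1 gives $c\cap W^s=\emptyset$, a contradiction. Incoming curves are treated with $-r$. ∎

It follows that if $u$ is $O(h^\sigma)$ at one of the two points $z_\pm$ of a free transversal cell, then both lie outside $W^\sigma$. So condition (c) in Lemma 4.1 also holds whenever $O$ contains no normal points.

In a boundary chart, let $\mathbf e$ be the unit vector in the $\xi_n$-direction.

**Lemma 4.3.** *Let $\mathcal G$ be a compact set of glancing points in free cells in a chart, and let $\varepsilon>0$. There is a $\delta_0>0$ with the following property. If $z_0\in W^s$, $\operatorname{dist}(z_0,\mathcal G)<\delta_0$ and $0<\delta<\delta_0$, then for each sign there are $z_1\in W^s$ and $\mu\ge0$ such that*
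$$t(z_1)=t(z_0)\pm\delta,\qquad|z_1-z_0\mp(\delta H(z_0)+\mu\mathbf e)|\le\varepsilon\delta.$$

*Proof.* A glancing cell contains only one point of $\Sigma$. So for small $\delta_1$ and $\delta_0\ll\delta_1$, we have $|H-H(z_0)|<\varepsilon/4$ on $O\cap\Sigma$, where $O=\{|y-y(z_0)|<\delta_1\}$.

Let $D$ be a mollification of the distance to the half-line $[0,\infty[\,\mathbf e$, within $\alpha$ of that distance. Then $|\nabla D|\le1$ and $\partial_{\mathbf e}D\le0$. With $t_0=t(z_0)$, set
$$\phi(z)=\tfrac\varepsilon2(t-t_0)+2\alpha-D\big(z-z_0-(t-t_0)H(z_0)\big).$$
This function is monotone. It satisfies $\phi(z_0)>0$, and $H\phi\ge\varepsilon/4$ on $O\cap\Sigma$. Let $\zeta(t)$ fall from 1 to 0 within distance $\alpha$ of $t_0+\delta$. For small $\alpha$, the set $K$ of Lemma 4.1 is compact in $O$.

If the required $z_1$ did not exist for the upper sign, then condition (a) would hold for small $\alpha$. Lemma 4.1 would give $z_0\notin W^s$, a contradiction. For the lower sign, change the signs of the first term of $\phi$ and of the argument of $D$, and cut off at $t_0-\delta$. ∎

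We record a compactness property of rays with $F$ in a compact subset of $-J$. On a bounded time interval the number of jumps is bounded, because a ray leaving a normal point stays in the interior for a fixed time. The mass of $\mu$ is also bounded, as one sees by differentiating $\xi\cdot\nabla d(x)$ with the help of (1.3). So rays have uniformly bounded variation.

By Helly's theorem, every sequence of such rays has a subsequence converging to a ray. If the rays pass through the cells of points $z_k$, and $z_k\to z$, then the limit passes through the cell of $z$. Also, a ray on a bounded open interval extends to the endpoints.

**Theorem 4.4.** *Let $u$ satisfy (2.4). Through every free cell meeting $W^s$ there passes a ray contained in $W^s$. In each time direction it continues forever, or until it reaches a cell that is not free.*

*Proof.* By the extension property just noted and Zorn's lemma, it suffices to find a short ray in each direction. For non-glancing cells this is Lemma 4.2.

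Let $z_0$ be glancing. Choose a compact neighborhood of $z_0$ in $\Sigma$ that lies in a chart and in free cells, and contains no normal points. Let $\mathcal G$ be its set of glancing points. Given $\varepsilon$, choose $\delta_0\le\varepsilon$ by Lemma 4.3, and then $\delta\ll\delta_0$. We construct points $z_k\in W^s$ at times $t_0+k\delta$, joined by curves.

* If $\operatorname{dist}(z_k,\mathcal G)<\delta_0$, follow the straight line with velocity $H(z_k)$ for time $\delta$. Then move to the point $z_{k+1}$ given by Lemma 4.3.
* Otherwise, follow the exact trajectory for time $\delta$. It has at most one reflection, which is transversal. It stays in $W^s$ by Lemma 4.2.

Since $y$ changes by $O(\delta)$ in each step, the construction continues for a time independent of $\varepsilon$. The resulting curve $z^\varepsilon$ stays within $O(\varepsilon)$ of $W^s$ and satisfies
$$dz^\varepsilon=H(z^\varepsilon)\,dt+\mathbf e\,d\mu^\varepsilon+d\rho^\varepsilon .$$
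The error $\rho^\varepsilon$ has total variation $O(\varepsilon)$. The measure $\mu^\varepsilon\ge0$ is carried by times where $d=O(\varepsilon)$, and its mass is bounded because $\xi_n$ is bounded. By Helly's theorem, a subsequence converges as $\varepsilon\to0$ to a solution of (1.3) lying in $W^s$. The backward direction is treated in the same way. ∎

*Proof of Theorem 1.3 $1^\circ$.* Apply Theorem 4.4 to $u_h=\psi(h\Lambda)u=\psi(-hD_t)u$, where $\psi=1$ near 1. All cells are free, and $u_h$ agrees microlocally with $u$ near $\tau=-1$.

A ray in $W^s$ with $\tau$ near $-1$ lies in $\operatorname{WF}^s(u)$. This is clear at its interior and glancing points, and its other points are limits of interior ones. The assertions about rays follow for finite $s$.

If $z\in\operatorname{WF}^\infty(u)\cap\Sigma$, there are points $z_k\to z$ with $z_k\in\operatorname{WF}^{s_k}(u)$ and $s_k<\infty$. By Lemma 3.3, the cell of $z_k$ meets $W^{s_k}$. A limit of the corresponding rays lies in $\operatorname{WF}^\infty(u)$ and passes through the cell of $z$. This treats $s=\infty$.

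Finally, suppose that $S^\infty(u)$ is empty. Lemma 3.3, with localizers $\beta(t,hD_t)$, gives $\|\psi(h\Lambda)u_0\|=O(h^\infty)$. Hence $u_0\in\bigcap_kD(P_D^k)$. ∎

**Remark 4.5.** Let $F$ be Riemannian. Use geodesic normal coordinates, so that $F^2=\xi_n^2+R(x,\xi')$, and let $F=1$. Put $\varkappa=-\frac12\partial_{x_n}R$. Then (1.3) gives
$$\dot x_n=\xi_n,\qquad d\xi_n=\varkappa\,dt+d\mu,\qquad \tfrac d{dt}\xi_n^2=2\varkappa\xi_n,\qquad\tfrac d{dt}(\xi_n^2-2\varkappa x_n)=O(x_n).$$
Suppose the curve is glancing at $t=0$. If $\varkappa(0)>0$, then $x_n$ is strictly convex near 0, so the curve leaves the boundary at once. If $\varkappa(0)\le0$, then $\xi_n^2=O(|t|^3)$, so the curve is tangent to the gliding vector field. These are the defining properties of generalized bicharacteristics [7, Sect. 24.3].

## 5. The law of reflection below order $1+2a$

A jump is transmitted by the low spatial frequencies of $u$. We show that these are almost one power of $h$ smaller than $u$ itself.

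**Lemma 5.1.** *Let $u=e^{-it\Lambda}\psi_1(h\Lambda)v$, where $\psi_1\in C_0^\infty(-J)$ and $\|v\|\le1$. Let $\beta_0\in C_0^\infty(\mathbb R)$ and $\varepsilon>0$. If $\varepsilon_1$ is sufficiently small and $X=\chi(hD_x/\varepsilon_1)$, then*
$$\|X\beta_0(t)u\|_{L_2H^{-1/2}}+\|\beta_0(t)u\|_{L_2H^{-1}}\le Ch^{1-\varepsilon}.\tag{5.1}$$

*Proof.* Put $w=\beta_0u$ and $U=Xw$. Then $r^+Lw=O(h)$ in $L_2$. In Lemma 3.1 with $B=X^2$, the frequencies $|hD_x|\ge\varepsilon_1$ contribute $O(h)$ to the last term. Since $[L,X]=O(h)$, we get
$$|(LU,U)|\le C(h+h^{\kappa_0}\|U\|_0^2).$$
For small $\varepsilon_1$ we have $-(LU,U)\ge c\|U\|_0^2$. Hence $\|U\|_0\le Ch^{1/2}$.

Let $\rho=h^{1-\varepsilon}$. On $\{d<-\rho\}$, $U$ is negligible. On $\{d>\rho\}$ we have $XLw=O(h)$, and therefore
$$U=\theta(hD_t)^{-1}h^{2a}PU+O(h)\quad\text{in }L_2(\{d>\rho\}).$$
Let $0<r<\frac12$. Multiplication by $1_{d>\rho}$ is bounded on $H^{-r}$, uniformly in $\rho$. By Hardy's inequality, multiplication by $1_{|d|\le\rho}$ has norm $O(\rho^r)$ from $L_2$ to $H^{-r}$. Thus
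$$\|U\|_{L_2H^{-r}}\le C\rho^rh^{1/2}+C_r(\varepsilon_1+h)^{2a}\|U\|_{L_2H^{-r}}+Ch,$$
where $C_r$ is independent of $\varepsilon_1$. Take $r$ close to $\frac12$, and then $\varepsilon_1$ so small that the middle term can be absorbed. This bounds the first term in (5.1). The bound for the second follows, since $\|(I-X)w\|_{L_2H^{-1}}\le Ch$. ∎

By duality, (5.1) has the following consequence for (2.5). If $g$ is supported in a fixed time interval and $Xg=g+O(h^\infty)$, then
$$\|\langle t\rangle^{-1}G_+r^+g\|_a\le Ch^{-\varepsilon}\|g\|_{L_2H^{1/2}}+O(h^\infty).\tag{5.2}$$

*Proof of Theorem 1.3 $2^\circ$.* Write $u$ for $\psi(h\Lambda)u$, and put $\kappa=\min\{2a,\frac12,\frac12(1+2a-s)\}$.

We now treat each line $\{\xi\in\mathbb R\nu(x)\}$, $x\in\partial\Omega$, as a separate transversal boundary cell. At these new cells we use tangential localizers that coincide microlocally near $\xi=0$ with some $\beta(t,x,hD_t)$. Accordingly, neutral functions may now depend on $x'$ near the normal points. We claim that Lemma 3.3, and Proposition 3.4 for neutral $q$, remain true at the new cells for all orders $\sigma\le s$.

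Let $B\prec B'$ be such localizers, adapted to standard neighborhoods. We first show that
$$\|h^{2a}[P^\flat,B]u\|_{L_2H^{1/2}}\le Ch^\kappa(\|B'u\|_0+h^s).\tag{5.3}$$
Up to a negligible error, the commutator is $[P^\flat,\beta]$. Choose cutoffs $\zeta(x)$ and $\beta_1(t,hD_t)$ equal to 1 near $\operatorname{supp}\beta$, such that $B'=I$ near $\xi=0$ over their supports. Split
$$u=\zeta\beta_1u+(1-\zeta)\beta_1u+(1-\beta_1)u.$$

* The operator $[P^\flat,\beta]$ has order $2a-1$, uniformly in $h$, and is negligible on frequencies $|hD_x|>3\varepsilon_0$. So the first term contributes $O(h^{\min\{2a,1/2\}}\|B'u\|_0)$.
* The operator $\beta P^\flat(1-\zeta)$ is smoothing in $x$, uniformly in $h$. By (5.1), the second term contributes $O(h^{1+2a-\varepsilon})$.
* The third term contributes negligibly.

This proves (5.3). By Lemma 3.2 with this $\kappa$, (3.5) holds at the new cells. So Lemma 3.3 holds there.

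In the proof of Proposition 3.4, the source $f$ acquires an additional low-frequency term of size $O(h^\kappa)$. Estimate (3.3) and step (i) are unaffected. So is (3.7), because the operator $A$ there vanishes microlocally near $\xi=0$. Step (iv) is not needed at the new cells. It remains to prove (iii), and by polarization it suffices to treat $k=b^2$.

Let $A$ be a localizer of the new kind with real symbol $b$, and put $v=h^{-\sigma}Au$. Then, up to negligible terms,
$$r^+Lv=r^+(g^\sharp+g^\flat),\qquad g^\sharp=[L^\sharp,A]w,\qquad\|g^\flat\|_{L_2H^{1/2}}\le Ch^\kappa .$$
Put $v'=v-\beta_0(t)G_+r^+g^\flat$, where $\beta_0=1$ near the time support of $A$. Applying (5.2) with $\varepsilon=\kappa/2$ and $3\varepsilon_0<\varepsilon_1$, we get
$$\|v-v'\|_a=O(h^{\kappa/2}),\qquad r^+Lv'=r^+g^\sharp+O(h^{1+\kappa/2}).$$
Since $(Lv',v')$ is real and $\|g^\sharp\|_{-a}\le Ch$, it follows that $\operatorname{Im}(g^\sharp,v)=O(h^{1+\kappa/2})$. On the other hand, (3.3) and the symbolic calculus give
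$$2h^{-1}\operatorname{Im}(g^\sharp,v)=-\mathcal N(b^2)+O(h^\gamma).$$
This proves (iii), and with it the claim.

The proof of Lemma 4.2 $2^\circ$ now applies to the new cells, with
$$\omega=(t-t_0)^2+(\tau-\tau_0)^2+|x'-x_0'|^2+\omega_0(|\xi'|).$$
Hence, if $S^s(u)$ contains a normal point over $x_0$, it contains both the incoming and the outgoing curve over the same $x_0$. In Theorem 4.4 we can therefore always continue by ordinary reflection. ∎

## 6. The occurrence of jumps

In this section $P=(-\Delta)^a$, $0<a<1$. Off the diagonal its kernel is $-c_{n,a}|x-\tilde x|^{-n-2a}$, with $c_{n,a}>0$. Sobolev norms at a fixed time are semiclassical when they carry the subscript $h$.

### 6.1 Reflected pulses

We use the following result of Kwaśnicki [10, Th. 1.1, Ex. 6.1, Lemmas 4.21 and 4.27]; see also [11, Sect. 3]. Let $\vartheta=(1-a)\pi/4$. There is a completely monotone function $M$ such that
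$$E(r)=1_{r>0}\big(\sin(r+\vartheta)-M(r)\big)$$
solves $|D|^{2a}E=E$ on $]0,\infty[$. Moreover, $E(r)=O(r^a)$ at 0, $M(r)=O(r^{-1-2a})$ at infinity, and
$$\int_0^\infty M\,dr=\cos\vartheta-\sqrt a.\tag{6.1}$$
By complete monotonicity, the two bounds persist under powers of $r\partial_r$.

Take $\beta\in C_0^\infty(]\frac12,2[)$ with $\beta\ge0$ and $\beta(1)>0$, and put
$$\Phi(t,r)=\int e^{-it\lambda}E(\lambda r)\beta(\lambda)\,d\lambda .$$
Let $a_\pm=\pm e^{\pm i\vartheta}/(2i)$. Integration by parts in $\lambda$ shows that
$$\Phi(t,r)-\eta(r)\sum_\pm a_\pm\hat\beta(t\mp r)\tag{6.2}$$
decreases rapidly in $t$, with values in $H^a\cap L_1$. By Abel summation and (6.1),
$$I_\beta(t):=\int\Phi(t,r)\,dr=\sqrt a\int e^{-it\lambda}\beta(\lambda)\lambda^{-1}d\lambda .$$

Let $6t_1$ be less than the width of the collar, and write $dx=j\,dS(x')\,dx_n$ there. For $b\in C^\infty(\partial\Omega)$, nonnegative and not zero, put $c=\chi(d/3t_1)\,j^{-1/2}b(x')$. Then $2\nabla d\cdot\nabla c+c\Delta d=0$ for $|d|\le3t_1$.

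Solving the higher transport equations along the normals, we obtain symbols $c_\pm(x,k)$ of order $-1$ in $k$ such that
$$(\Delta+k^2)\big(e^{\pm ikd}(c+c_\pm)\big)=O(k^{-\infty})\quad\text{for }|d|\le3t_1.$$
They vanish for $d=0$, and are supported in the collar over $\operatorname{supp}b$. Define
$$\varphi=h^{-1/2}c\,\Phi\Big(\frac th,\frac dh\Big)+h^{-1/2}1_\Omega\sum_\pm a_\pm\int e^{i\lambda(\pm d-t)/h}c_\pm\Big(x,\frac\lambda h\Big)\beta(\lambda)\,d\lambda.\tag{6.3}$$
Then $\varphi(t)\in\dot H^a(\overline\Omega)$, with bounded $H^a_h$-norm.

For smooth $f$, the substitution $d=hr$ gives
$$h^{-1/2}\int\varphi(ht,x)f(x)\,dx\longrightarrow I_\beta(t)\int_{\partial\Omega}bf\,dS\quad\text{as }h\to0.\tag{6.4}$$
The left-hand side is $O(\langle t\rangle^{-2})$ for $|t|\le t_1/h$. This follows from (6.2), since $\beta$ vanishes near 0. Both statements are uniform for $f$ in bounded sets of $C^\infty$.

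Fix $\kappa$ with $\frac12+a<\kappa<\min\{2,\frac12+2a\}$. Then fix $\varepsilon>0$ so small that $\kappa-\varepsilon>\frac12+a$ and $\kappa+\varepsilon<2$. Put $t_h=h^{1-\varepsilon}$.

**Lemma 6.1.** *In $H_h^{-a}(\Omega)$, the function $r^+L\varphi(t)$ is $O(h^\kappa)$ for $|t|\le t_h$, and negligible for $t_h\le|t|\le2t_1$.*

*Proof.* Applying $\theta(hD_t)$ to $\varphi$ merely replaces $\beta$ by $\lambda^{2a}\beta$. For $t_h\le\pm t\le2t_1$, (6.2) shows that $\varphi$ differs negligibly from the smooth wave
$$h^{-1/2}a_\pm\int e^{i\lambda(\pm d-t)/h}(c+c_\pm)\beta\,d\lambda\tag{6.5}$$
on $\mathbb R^n$. This wave solves the ordinary wave equation for $|t|<3t_1$, up to a negligible error. It is microlocalized where $\ell$ is a smooth multiple of $|\xi|^2-\tau^2$. The second assertion follows.

Now let $|t|\le t_h$. Since $c_\pm(x,\lambda/h)=O(h|d|)$, the second term in (6.3) is $O(ht_h)$ in $H^1_h$. Its contribution is therefore $O(h^\kappa)$.

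Write the first term as $c\,\Psi(d)$, where $\Psi(r)=h^{-1/2}\Phi(t/h,r/h)$. The expansion of a $\psi$do applied to an oscillating function gives, in the collar,
$$P(ce^{ikd})-|k|^{2a}ce^{ikd}=e^{ikd}\big(c_1(x)\,k\langle k\rangle^{2a-2}+R(x,k)\big).$$
Here $c_1=-ia(2\nabla d\cdot\nabla c+c\Delta d)$ vanishes for $|d|\le3t_1$, and all $x$-derivatives of $R$ are $O(\langle k\rangle^{2a-2})$. Outside the collar, the left-hand side decreases rapidly in $k$.

Integrate this identity against $\hat\Psi(k)$. For the term with $c_1$ use pseudolocality in one variable, and for the term with $R$ use a Fourier expansion in $x$. With ordinary Sobolev norms, we obtain
$$\|P(c\Psi(d))-c\,(|D|^{2a}\Psi)(d)\|_{L_2(\Omega)}\le C\|\Psi\|_{H^{2a-2}}+C\|\Psi\|_{H^1(]2t_1,\infty[)}.$$
The last norm is $O(h^{1/2+2a})$, by the decay of $M$. Since $|\hat\Psi|\le Ch^{1/2}$ and $\|\Psi\|_{L_2}\le C$, we also have
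$$\|\Psi\|_{H^{2a-2}}\le C|\log h|\,(h^{1/2}+h^{2-2a}).$$
Finally, $h^{2a}|D|^{2a}\Psi=\theta(hD_t)\Psi$ for $r>0$. Multiplication by $h^{2a}$ gives the bound $O(h^\kappa)$. ∎

Let $g=\chi(t/t_1)\,r^+L\varphi$. By Lemma 6.1 and (2.5), $G_\pm g$ is $O(h^{\kappa-\varepsilon})$ in $H_h^a$ at all times. The function $\varphi-G_\pm g$ solves the homogeneous equation for $|t|<2t_1$, up to a negligible error.

On its $\tau$-spectrum, both $1-\psi_1(\lambda)$ and $\psi_1(\lambda)(\lambda+\tau)$ are smooth multiples of $\lambda^{2a}-\theta(\tau)$. So for $|t|\le t_1$ it differs negligibly from an exact wave $u^\pm=e^{-it\Lambda}v^\pm$, with $v^\pm$ in the range of $\psi_1(h\Lambda)$. We have shown that
$$\|u^\pm(t)-\varphi(t)\|_{H^a_h}=\begin{cases}O(h^{\kappa-\varepsilon}),&|t|\le t_1,\\ O(h^\infty),&2t_h\le\mp t\le t_1.\end{cases}\tag{6.6}$$

### 6.2 Proof of Theorem 1.4

$1^\circ$. Construct a second pulse $\varphi'$ from a pair $(b',\beta')$ with $\operatorname{supp}b'\cap\operatorname{supp}b=\emptyset$. Put $\beta_0(t)=\chi(2t/t_1)$. Since $r^+Lu^+=0$,
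$$0=(u^+,\beta_0L\varphi')+(u^+,[L,\beta_0]\varphi').\tag{6.7}$$

By Lemma 6.1 and (6.6), replacing $u^+$ by $\varphi$ in the first term causes an error
$$O(t_h\,h^{2\kappa-\varepsilon})=o(h^{2+2a}).$$
The spatial supports of $\varphi$ and $\varphi'$ are disjoint, so only the off-diagonal kernel of $P$ contributes. By (6.4) and dominated convergence,
$$(\varphi,\beta_0L\varphi')=-c_{n,a}h^{2+2a}\Big(\int I_\beta\overline{I_{\beta'}}\,dt\iint\frac{b(x)\,b'(\tilde x)}{|x-\tilde x|^{n+2a}}\,dS\,dS+o(1)\Big).$$
The leading coefficient is not zero, because $\int I_\beta\overline{I_{\beta'}}\,dt=2\pi a\int\beta\beta'\lambda^{-2}d\lambda>0$.

In the second term of (6.7), $[L,\beta_0]\varphi'=h(\omega_-+\omega_+)+O(h^\infty)$. The functions $\omega_\pm$ are bounded in $L_2$. They are microlocalized on the normal rays over $\operatorname{supp}b'$, with $t_1/2\le\pm t\le t_1$ and $-\tau\in\operatorname{supp}\beta'$. By (6.6) and the disjointness of the supports, $(u^+,\omega_-)$ is negligible. Hence, for some $c_0>0$ and all small $h$,
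$$|(u^+,\omega_+)|\ge c_0h^{1+2a}.\tag{6.8}$$

We now pass to a single solution. Take functions $b_j$ with supports shrinking to $x_0$. Let $u_j^+=e^{-it\Lambda}v_j$ be the corresponding waves, with $h=h_j$. Fix two countable families:

* pairs $(b',\beta')$ whose supports form arbitrarily small neighborhoods of every point of $(\partial\Omega\setminus\{x_0\})\times\{1\}$;
* homogeneous microlocal cutoffs $A_i$ in $\{-t_1<t<0,\ \tau\neq0\}$, whose microsupports avoid the incoming ray to $x_0$ and whose elliptic sets cover its complement.

Choose $h_j\le h_{j-1}/100$ so small that the following conditions hold.

* $\|v_j\|\le2^{-j}|\log h_j|$.
* (6.8) holds with $c_0=|\log h_j|^{-1}$, for those of the first $j$ pairs that have $\operatorname{supp}b'\cap\operatorname{supp}b_j=\emptyset$.
* $\|A_iu_j^+\|_{H^j}\le2^{-j}$, for those $i\le j$ for which $A_i$ avoids the incoming rays over $\operatorname{supp}b_j$. This is possible by (6.5) and (6.6).

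Set $u_0=\sum_j|\log h_j|^{-1}v_j\in L_2(\Omega)$. Every $A_iu$ is smooth. So for $-t_1<t<0$, the set $S^\infty(u)$ is contained in the incoming ray to $x_0$.

The $v_j$ have widely separated spectral supports. For each fixed pair $(b',\beta')$ we therefore have
$$|(u,\omega_+)|\ge\tfrac12|\log h|^{-2}h^{1+2a}\quad\text{for }h=h_j,\ j\text{ large}.$$
Let $s>1+2a$, and suppose that the outgoing ray from some $x\ne x_0$ is not in $S^s(u)$. By Lemma 4.2, it is then disjoint from $S^s(u)$. So $(u,\omega_+)=O(h^s)$ when $(b',\beta')$ is concentrated near $(x,1)$, which is a contradiction.

The outgoing ray from $x_0$ is in $S^s(u)$ because this set is closed. By Theorem 1.3, some incoming ray must be singular, and it can only be the ray to $x_0$.

$2^\circ$. The function $f=P_Du_0$ is smooth on $\overline\Omega$. It is strictly negative on $\partial\Omega$, by the sign of the kernel. The scalar product $(e^{-it\Lambda}f,u^-(t))_{L_2(\Omega)}$ is independent of $t$. Evaluating it at $t=0$ by (6.4) and (6.6), we find that it equals
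$$h^{1/2}\Big(I_\beta(0)\int_{\partial\Omega}bf\,dS+o(1)\Big),\qquad I_\beta(0)>0.$$
For $t_1/2\le t\le t_1$, $u^-$ agrees up to a negligible error with the outgoing wave (6.5). Integrate in $t$ against a cutoff supported in this interval, and concentrate $(b,\beta)$ near $(x,1)$. It follows that the outgoing ray from any $x\in\partial\Omega$ lies in $S^\sigma(e^{-it\Lambda}f)$ for all $\sigma>\frac12$. Since $e^{-it\Lambda}f=|D_t|^{2a}u$, it lies in $S^{\sigma+2a}(u)$. ∎

## 7. The Poisson relation

*Proof of Theorem 1.5.* Let $T_0$ be a time as in the theorem. No ray returns to its initial cell, shifted in time, after time $T_0$. Indeed, such a ray would extend periodically. It would then either be a periodic billiard trajectory, or consist of trajectories joining normal points.

By the compactness of rays, each cell meeting $\Sigma$ therefore has a standard neighborhood $N$ with this property: for $T$ near $T_0$, no ray joins a cell meeting $\overline N$ to a cell meeting its time translate $\overline N+T$.

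Let $\psi\in C_0^\infty(]\frac12,2[)$, and define $G_\pm$ by (2.5). The operator $\mathcal E=\frac hi(G_+-G_-)$ has the kernel $e^{-i(t-t')\Lambda}\psi(h\Lambda)$ in the time variables, and its rank is $O(h^{-n})$. Let $U_Tw(t)=w(t+T)$. Let $\beta=\beta_0(t)\beta_1(hD_t)$, where $\int\beta_0=1$ and $\beta_1=1$ near $-\operatorname{supp}\psi$. Then
$$\sum_j\psi(h\lambda_j)e^{-iT\lambda_j}=\operatorname{Tr}(\beta U_T\mathcal E).\tag{7.1}$$

Choose finitely many admissible localizers $B_j$, with microsupports in smaller standard neighborhoods inside sets $N_j$ as above. We require that the sets where $B_j=I$ cover $\Sigma\cap\operatorname{supp}\beta$. Write
$$\beta=\sum_jA_j+R,\qquad A_j=\beta B_j\prod_{i<j}(I-B_i),\qquad R=\beta\prod_j(I-B_j),$$
with the factors in each product ordered by decreasing index.

The microsupport of $R$ misses $\Sigma$. Enlarging $\beta$ and shrinking the $B_j$ slightly produces a chain as in Lemma 3.3. That lemma shows that $RU_T\mathcal E$ is negligible.

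Next choose $B_j'\succ B_j$ with microsupport in $N_j$. By cyclicity of the trace,
$$\operatorname{Tr}(A_jU_T\mathcal E)=\operatorname{Tr}(A_jU_T\mathcal EB'_j)+O(h^\infty).$$
Let $g_h$ be any bounded family in $L_2$, and put $u=G_\pm B_j'g_h$. All cells that do not meet $N_j$ are free, and $W^s$ is empty for large $\mp t$. By Theorem 4.4, every cell meeting $W^s$ is joined by a ray to a cell meeting $N_j$. Hence $W^s$ misses $\overline N_j+T$ for every $s$, and Lemma 3.3 shows that $A_jU_Tu$ is negligible.

Since $g_h$ was arbitrary, $A_jU_T\mathcal EB_j'$ has negligible operator norm, uniformly for $T$ near $T_0$. Its rank is $O(h^{-n})$, so its trace is negligible too.

Thus (7.1) is $O(h^\infty)$ uniformly near $T_0$, for every $\psi\in C_0^\infty(]\frac12,2[)$. The same holds for its $T$-derivatives, which have the same form up to a power of $h$. Summation over a dyadic partition of unity shows that $\sum_je^{-iT\lambda_j}$ is smooth near $T_0$. ∎
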